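\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\thf}{\tfrac{1}{2}}
\newcommand{\nb}{\overline{n}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Nonvanishing Quadratic Twists in Degree Six}
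\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is an old question whether an automorphic $L$-function has infinitely many quadratic twists that are nonzero at the central point. We show that a symplectic $L$-function of degree six, over any number field, has infinitely many such twists as soon as it has one. This applies in particular to a product of three modular $L$-functions. The proof studies a Dirichlet series formed from the Whittaker coefficients of a cusp form on the metaplectic group $\Mp_6$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the central values of quadratic twists of $L$-functions of degree six. Let $F$ be a number field with adele ring $\A$. We call
\[
\Pi=\Pi_1\boxplus\cdots\boxplus\Pi_j
\]
\emph{symplectic of degree six} if the $\Pi_i$ are distinct self-dual cuspidal representations of $\GL_{n_i}(\A)$, with $\sum n_i=6$, and each $L(s,\Pi_i,\wedge^2)$ has a pole at $s=1$. For $d\in F^\times$ let $\chi_d$ be the character attached to $F(\sqrt d)/F$. We count the trivial character as quadratic. Our main result is the following.

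\begin{theorem}\label{main}
Let $\Pi$ be symplectic of degree six, and suppose that $L(\thf,\Pi\otimes\chi_0)\neq0$ for one quadratic character $\chi_0$. Then for any finite set $S$ of finite places there are infinitely many quadratic characters $\chi$ such that
\[
L(\thf,\Pi\otimes\chi)\neq0\qquad\text{and}\qquad\chi_v=\chi_{0,v}\ \text{ for all } v\in S.
\]
\end{theorem}

\begin{remark}
We do not assume that $\Pi$ is cohomological or satisfies the Ramanujan conjecture. One expects the hypothesis on $\chi_0$ to follow from a condition on root numbers, but we do not prove this. Nor do we bound from below the number of these $\chi$ up to a given conductor.
\end{remark}

The closest earlier result is a theorem of Munshi on a product of two $L$-functions of degree two.

\begin{theorem}[Munshi \cite{Munshi}]
Let $f_1,f_2$ be cuspidal Hecke eigenforms for $\SL_2(\Z)$. If $L(\thf,f_1\otimes\chi_d)L(\thf,f_2\otimes\chi_d)\neq0$ for one fundamental discriminant $d$, then this holds for infinitely many.
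\end{theorem}

Theorem \ref{main} gives the same conclusion for three forms of any level.

\begin{cor}\label{three}
Let $f_1,f_2,f_3$ be distinct cuspidal newforms with trivial character, each either holomorphic or a Maass form. If
\[
L(\thf,f_1\otimes\chi_d)L(\thf,f_2\otimes\chi_d)L(\thf,f_3\otimes\chi_d)\neq0
\]
for one fundamental discriminant $d$, possibly $d=1$, then this holds for infinitely many.
\end{cor}

It also applies to $L$-functions that do not factor.

\begin{cor}\label{primitive}
\textup{(a)} Let $f$ be a holomorphic newform of even weight and trivial character, without complex multiplication. If $L(\thf,\Sym^5f\otimes\chi_d)\neq0$ for one fundamental discriminant $d$, then this holds for infinitely many.

\textup{(b)} Let $E$ be an elliptic curve over a cyclic cubic field $K$ which is not isogenous to its Galois conjugates. If $L(E/K,1)\neq0$, then there are infinitely many squarefree $d\in\Z$ for which $L(E^{(d)}/K,1)\neq0$ and $E^{(d)}(K)$ is finite.
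\end{cor}

Much more is known in small degree. In degree two, no initial twist is needed.

\begin{theorem}[Waldspurger \cite{W91}, Friedberg--Hoffstein \cite{FH}]
Let $\Pi$ be a cuspidal representation of $\PGL_2(\A)$. If some quadratic twist of $\Pi$ has root number $+1$, then $L(\thf,\Pi\otimes\chi)\neq0$ for infinitely many quadratic $\chi$.
\end{theorem}

Averaging over $\chi$ by means of double Dirichlet series reaches degree three \cite{BFH96,CD}. In degree four, Radziwi\l\l\ and Yang \cite{RY} obtain nonvanishing over $\Q$ when Dirichlet characters of all orders are allowed. Gan and Ichino \cite{GI} single out quadratic twists of symplectic $L$-functions as the obstacle to extending Waldspurger's methods to higher rank.

There are also arithmetic approaches to simultaneous nonvanishing. Congruence methods give quadratic twists of holomorphic forms under hypotheses on the Galois representations modulo $2$; see Kriz and Nordentoft \cite{KN}. For elliptic curves over $\Q$ one can argue from Goldfeld's conjecture \cite{Gold}. We know of no earlier result on quadratic twists that covers a general symplectic $\Pi$ of degree six, or even three general Maass forms.

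We do not average $L$-values. By work of Ginzburg, Rallis and Soudry \cite{GRS}, one nonzero central value produces a cuspidal representation $\pi$ of the double cover $\Mp_6(\A)$ of $\Sp_6(\A)$. It has a Whittaker coefficient $W_d$ for each $d\in F^\times$, defined in \eqref{whit}, and every nonzero $W_d$ produces a nonzero twist. Theorem \ref{main} is thereby reduced to the next statement, in which $q_v$ is the size of the residue field at $v$.

\begin{theorem}\label{meta}
Let $\pi$ be an irreducible genuine cuspidal representation of $\Mp_6(\A)$ on which $W_1$ is not identically zero. Suppose that for almost all $v$ its Satake parameters satisfy
\begin{equation}\label{JS}
q_v^{-1/2}<|\alpha_{i,v}|<q_v^{1/2},\qquad i=1,2,3.
\end{equation}
Let $S$ be a finite set of finite places. Then there are infinitely many classes $d\in F^\times/(F^\times)^2$, trivial at every place of $S$, for which $W_d$ is not identically zero on $\pi$.
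\end{theorem}

This is a rank three counterpart of the theorem that a cusp form of half-integral weight supported on finitely many square classes is a combination of theta series. That theorem is due to Vign\'eras \cite{Vig} and to Gelbart and Piatetski-Shapiro \cite{GPS}.

Our proof uses the integral
\begin{equation}\label{integral}
\int_{\SL_2(F)\backslash\SL_2(\A)}\Phi(g)E(g,s)\,dg,
\end{equation}
where $\Phi$ is a Fourier coefficient of a form in $\pi$ and $E$ is an Eisenstein series of half-integral weight. On the linear group this is the integral of Bump and Ginzburg \cite{BG} for the spin $L$-function. Bump, Friedberg and Hoffstein applied a metaplectic version of it to Eisenstein series \cite{BFH96}. For a cusp form, \eqref{integral} is a Dirichlet series in the $W_d$, and it has a meromorphic continuation. We show that if only finitely many square classes occurred, it would have infinitely many zeros in a bounded region. This is the mechanism by which Estermann \cite{Est} and Kurokawa \cite{Kur} found natural boundaries of Euler products.

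Two obstacles have to be overcome. First, a zero of an Euler factor need not be a zero of the continued series, since the rest of the series may have a pole there. We rule this out by changing the local vector, which removes the zero without creating new poles of \eqref{integral}.

Second, the Euler factor is a quotient of polynomials of degrees five and eight, and its numerator could cancel completely. We show that \eqref{JS} is just enough to keep one zero.

Sections \ref{function} and \ref{constant} define $\Phi$ and compute its constant term. Section \ref{local} treats the Euler factor, and Section \ref{eisenstein} proves Theorem \ref{meta}. The results on $L$-values are deduced in Section \ref{values}. The theorems that we quote on metaplectic groups are stated in the appendix.

\section{The Automorphic Function $\Phi$}\label{function}

Fix a nontrivial character $\psi$ of $F\backslash\A$, and use self-dual additive measures. Let $G=\Sp_6$, and write
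\[
m(A)=\begin{pmatrix}A&0\\0&{}^tA^{-1}\end{pmatrix},\qquad
n(B)=\begin{pmatrix}1&B\\0&1\end{pmatrix},\qquad
\nb(C)=\begin{pmatrix}1&0\\C&1\end{pmatrix}
\]
for $A\in\GL_3$ and $B,C$ symmetric. The roots of the diagonal torus are $\pm e_i\pm e_j$ and $\pm2e_i$. Let $n_{ij}(b)=n(B)$, where $B$ has $b$ in positions $(i,j)$ and $(j,i)$ and zeros elsewhere. Let $\nb(y,z)=\nb(C)$, where the only nonzero entries of $C$ are $C_{23}=C_{32}=y$ and $C_{33}=z$.

A tilde denotes an inverse image in the metaplectic cover. The cover splits uniquely over $G(F)$ and over unipotent subgroups, compatibly with conjugation. It also splits over $G(\OO_v)$ when $q_v$ is odd. We use these splittings without comment. For a unipotent group $V$, put $[V]=V(F)\backslash V(\A)$, with total measure one.

Let $\pi$ be as in Theorem \ref{meta}, realized on its smooth vectors. These are rapidly decreasing functions, as are their derivatives. We write $g\phi$ for the right translate of $\phi\in\pi$ by $g$. Let $N_0$ be the group of all $m(A)n(B)$ with $A$ upper triangular and unipotent. For $d\in F$ put
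\begin{equation}\label{whit}
W_d(\phi)=\int_{[N_0]}\phi(u)\,\overline{\psi}(u_{12}+u_{23}+d\,u_{36})\,du.
\end{equation}
Then $W_0=0$ by cuspidality. A linear form on $\pi_v$ that transforms under $N_0(F_v)$ by $\psi(u_{12}+u_{23}+d\,u_{36})$ will be called a \emph{Whittaker functional of type $d$}.

The Weil index of $\det A$ defines a genuine unitary character $\kappa$ on the inverse image of the diagonal torus, trivial on rational points. For $a$ in the torus with lift $\tilde a$, the operator
\[
\rho(a)=\kappa(\tilde a)^{-1}\pi(\tilde a)
\]
does not depend on the lift, and $\rho$ is a representation of the torus. For a scalar $t$ we abbreviate $\rho(m(t1_3))$ to $\rho(t)$. If $\ell$ has type $d$, then $\ell\circ\rho(t)$ has type $dt^2$. Likewise the vanishing of $W_d$ depends only on the square class of $d$.

Let $H$ be the image of $\SL_2$ under
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto
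\begin{pmatrix}a1_3&bJ\\cJ&d1_3\end{pmatrix},
\qquad J=\begin{pmatrix}0&0&1\\0&-1&0\\1&0&0\end{pmatrix}.
\]
Its Borel subgroup $B_H$ consists of the torus $\{m(t1_3)\}$ and the unipotent group $N_H=\{n(bJ)\}$. Since $3$ is odd, $\widetilde H$ is the metaplectic cover of $\SL_2$.

Let $U$ be the unipotent group with roots
\[
e_1-e_2,\quad e_2-e_3,\quad e_1-e_3,\quad 2e_1,\quad e_1+e_2,\quad -e_2-e_3,\quad -2e_3.
\]
These are the roots that are positive on the cocharacter $m(\diag(t,1,t^{-1}))$. This cocharacter commutes with $H$, so $H$ normalizes $U$. For a matrix $u$ write
\[
\psi(u)=\psi(u_{12}+u_{23}).
\]
This is a character of $U(\A)$. It is fixed by $H$, because $QJ$ and $JQ$ are antisymmetric for $Q=E_{21}+E_{32}$. Hence
\begin{equation}\label{Phi}
\Phi_\phi(g)=\int_{[U]}\phi(ug)\,\overline\psi(u)\,du
\end{equation}
is a genuine function on $H(F)\backslash\widetilde H(\A)$.

For $u\in U(\A)$, the fourth row of $u\,m(t1_3)$ is $(0,0,0,t^{-1},0,0)$. This point therefore goes to infinity in $G(F)\backslash G(\A)$ at a polynomial rate as $|t|\to\infty$, uniformly in $u$. It follows that $\Phi_\phi$ is rapidly decreasing.

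\section{The Constant Term}\label{constant}

We now express the constant term of $\Phi_\phi$ through the $W_d$. The computation is the exchange of roots used in \cite{BG}; see also \cite[Chapter 7]{GRS}.

Put $U_0=UN_H$. Let $U_1$ be the unipotent group with roots
\[
e_1-e_2,\quad e_2-e_3,\quad e_1-e_3,\quad 2e_1,\quad e_1+e_2,\quad e_1+e_3,\quad 2e_2,\quad -2e_3.
\]
Let $U_2$ be obtained from $U_1$ by replacing $-2e_3$ with $e_2+e_3$, so that $U_2=\{u\in N_0:u_{36}=0\}$. Then $\psi$ is a character of each $U_i(\A)$, and we set
\[
C_i(\phi)=\int_{[U_i]}\phi(u)\,\overline\psi(u)\,du.
\]
The constant term of $\Phi_\phi$ at $g$ is $C_0(g\phi)$.

The group $U_0\cap U_1$ has codimension one in both $U_0$ and $U_1$, with complements $\{\nb(y,0)\}$ and $\{n_{13}(b)\}$. The element $\nb(y,0)$ normalizes $U_1$ and fixes $\psi$ on $U_0\cap U_1$. The same statements hold for $U_1\cap U_2$, with complements $\{\nb(0,z)\}$ and $\{n_{23}(b)\}$. From the identity
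\[
\nb(C)\,n(B)\,\nb(C)^{-1}=1+\begin{pmatrix}-BC&B\\-CBC&CB\end{pmatrix}
\]
we get
\begin{equation}\label{comm}
\begin{aligned}
\psi\big(\nb(y,z)\,n_{13}(b)\,\nb(y,z)^{-1}\big)&=\psi(-by),\\
\psi\big(\nb(0,z)\,n_{23}(b)\,\nb(0,z)^{-1}\big)&=\psi(-bz).
\end{aligned}
\end{equation}
The first conjugate lies in $U_1\cap U_2$ and the second lies in $U_2$.

Expand the integral of $\phi\overline\psi$ over $[U_0\cap U_1]$ in a Fourier series along $n_{13}(b)$. By \eqref{comm} and the left invariance of $\phi$ under $G(F)$, the result is $\sum_{\gamma\in F}C_1(\nb(\gamma,0)\phi)$. Replace $\phi$ by $\nb(y,0)\phi$ and integrate over $y\in F\backslash\A$. Then repeat the argument with the pair $U_1,U_2$. This gives
\begin{equation}\label{exchange}
C_0(\phi)=\int_\A C_1(\nb(y,0)\phi)\,dy,\qquad
C_1(\phi)=\int_\A C_2(\nb(0,z)\phi)\,dz.
\end{equation}
Both integrals converge absolutely. Indeed, the first integrand is bounded, and replacing $\phi$ by $n_{13}(b)\phi$ multiplies it by $\psi(-by)$. So it has compact support in the finite adeles, and differentiating in $b$ shows that it decays rapidly at the infinite places. The second integrand is treated in the same way. Finally, a Fourier expansion along $n_{33}(b)$ gives
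\begin{equation}\label{fourier}
C_2(\phi)=\sum_{d\in F^\times}W_d(\phi).
\end{equation}

At a finite place $v$ the integrations in \eqref{exchange} can be absorbed into the vector. Let $\mathcal L_v$ be the space of linear forms on $\pi_v$ that transform under $U_2(F_v)$ by $\psi$. It contains the Whittaker functionals of every type. For $\ell\in\mathcal L_v$ put
\[
\ell^\flat(\xi)=\iint_{F_v^2}\ell(\nb(y,z)\xi)\,dy\,dz.
\]

\begin{lemma}\label{sharp}
\textup{(a)} For each $\xi\in\pi_v$, the integrand is supported in a compact set independent of $\ell$. Hence there is a vector $\xi^\sharp$ with $\ell^\flat(\xi)=\ell(\xi^\sharp)$ for all $\ell\in\mathcal L_v$. Every vector of $\pi_v$ serves as $\xi^\sharp$ for some $\xi$.

\textup{(b)} The form $\ell^\flat$ is invariant under $N_H(F_v)$, and we may take $(\rho(t)\xi)^\sharp=|t|^{-4}\rho(t)\xi^\sharp$.

\textup{(c)} If $q_v$ is odd, $\psi_v$ has conductor $\OO_v$ and $\xi$ is fixed by $G(\OO_v)$, then we may take $\xi^\sharp=\xi$.
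\end{lemma}

\begin{proof}
The vector $\xi$ is fixed by $n_{13}(b)$ for small $b$, so \eqref{comm} confines $y$ to a compact set. On that set $\nb(y,0)\xi$ takes finitely many values, and the second formula in \eqref{comm} then confines $z$. In the situation of (c), this gives $y,z\in\OO_v$.

Now let $\xi'$ be any vector, and let $\pp$ be the maximal ideal of $\OO_v$. Choose $i$ so that $\nb(0,\pp^i)$ fixes $\xi'$, and let $\xi''$ be the average of $n_{23}(b)\xi'$ over the lattice dual to $\pp^i$. Choose $j$ so that $\nb(\pp^j,0)$ fixes $\xi''$, and let $\xi$ be the average of $n_{13}(b)\xi''$ over the lattice dual to $\pp^j$. By \eqref{comm},
\[
\ell(\nb(y,z)\xi)=\mathbf 1_{\pp^j}(y)\,\mathbf 1_{\pp^i}(z)\,\ell(\xi').
\]
Rescaling $\xi$ finishes the proof of (a).

For (b), integration in $z$ turns $\ell$ into a form that transforms by $\psi$ under $U_1(F_v)$. Integration in $y$ then gives a form that transforms by $\psi$ under $U_0(F_v)$, which contains $N_H(F_v)$. The last assertion holds because $\ell\circ\rho(t)\in\mathcal L_v$ and $\nb(y,z)\rho(t)=\rho(t)\nb(t^2y,t^2z)$.
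\end{proof}

We collect what has been shown. For a finite set $\Sigma$ of finite places, a superscript $\Sigma$ refers to the places outside $\Sigma$.

\begin{prop}\label{unfold}
Let $\xi_\Sigma=\bigotimes_{v\in\Sigma}\xi_v$ and $\xi_\Sigma^\sharp=\bigotimes_{v\in\Sigma}\xi_v^\sharp$. For every $\eta\in\pi^\Sigma$,
\begin{equation}\label{unfolded}
C_0(\xi_\Sigma\otimes\eta)=\int_{\A^\Sigma}\int_{\A^\Sigma}\sum_{d\in F^\times}W_d\big(\xi_\Sigma^\sharp\otimes\nb(y,z)\eta\big)\,dz\,dy.
\end{equation}
If the left side vanishes for all $\eta$, then $W_1(\xi_\Sigma^\sharp\otimes\eta)=0$ for all $\eta$.
\end{prop}

\begin{proof}
By Lemma \ref{sharp}, the integrations at $\Sigma$ in \eqref{exchange} are finite sums, uniformly in the other variables. Together with \eqref{fourier}, this gives \eqref{unfolded}.

Suppose the left side always vanishes. Replacing $\eta$ by $n_{13}(b)\eta$ shows that the inner integral, a continuous integrable function of $y$, has zero Fourier transform. So it vanishes at $y=0$ for all $\eta$. The same argument with $n_{23}(b)$ gives $C_2(\xi_\Sigma^\sharp\otimes\eta)=0$. Translating by $n_{33}(b)$, we get
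\[
\sum_{d}W_d(\xi_\Sigma^\sharp\otimes\eta)\,\psi(db)=0\qquad(b\in\A^\Sigma).
\]
Since $\A^\Sigma$ is dense in $F\backslash\A$, every coefficient vanishes.
\end{proof}

\section{The Local Dirichlet Series}\label{local}

Call a finite place $v$ \emph{good} if $q=q_v$ is odd, $\psi_v$ has conductor $\OO=\OO_v$, and $\pi_v$ is unramified and satisfies \eqref{JS}. Almost all places are good, and in this section we fix one. Let $\varpi$ be a uniformizer and $\xi_0\in\pi_v$ a spherical vector. Let $\Lambda$ be the Whittaker functional of type $1$ with $\Lambda(\xi_0)=1$; see Proposition \ref{BFH}. Give $\OO^\times$ measure one and define
\begin{equation}\label{Z}
Z(\xi,X)=\int_{F_v^\times}\Lambda^\flat(\rho(t)\xi)\,|t|^{-1}X^{\ord t}\,d^\times t
=\int_{F_v^\times}\Lambda(\rho(t)\xi^\sharp)\,|t|^{-5}X^{\ord t}\,d^\times t.
\end{equation}
The integrand vanishes for large $|t|$, so this is a Laurent series in $X$. It satisfies
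\begin{equation}\label{shift}
Z(\rho(t)\xi,X)=|t|X^{-\ord t}Z(\xi,X).
\end{equation}

Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ be the Satake parameters. The Weyl group $\mathcal W$ acts on Laurent polynomials in $x_1,x_2,x_3$ by permuting and inverting the variables. With $\delta=(3,2,1)$, put
\[
\mathcal D(f)=\left.\frac{\sum_{\sigma\in\mathcal W}\det(\sigma)\,\sigma f}{\sum_{\sigma\in\mathcal W}\det(\sigma)\,\sigma x^\delta}\right|_{x=\alpha}.
\]
The quotient is a Laurent polynomial, so this makes sense for every $\alpha$. By Proposition \ref{BFH}, the values of $\Lambda$ on translates of $\xi_0$ are given by
\begin{equation}\label{w}
w(\lambda)=\mathcal D\Big(x^{\lambda+\delta}\prod_{i=1}^3(1-rx_i^{-1})\Big),\qquad r=\pm q^{-1/2}.
\end{equation}
We use \eqref{w} to define $w(\lambda)$ for all $\lambda\in\Z^3$.

Let $\beta$ run over the eight products $\alpha_1^{\pm1}\alpha_2^{\pm1}\alpha_3^{\pm1}$, and put
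\[
P(Y)=\prod_\beta(Y-\beta)=\prod_\beta(1-\beta Y).
\]
If $g$ is $\mathcal W$-invariant then $\mathcal D(gf)=g(\alpha)\mathcal D(f)$. It follows that $\mathcal D(P(x_1x_2x_3)f)=0$ for all $f$. So for each $\lambda$, the two-sided sequence $k\mapsto w(\lambda+(k,k,k))$ satisfies the linear recurrence with characteristic polynomial $P$.

We first treat the spherical vector.

\begin{lemma}\label{numerator}
We have $Z(\xi_0,X)=N(X/q)/P(X/q)$, where $N$ is a polynomial of degree five with constant term $1$ and leading coefficient $\pm q^{-3/2}$.
\end{lemma}

\begin{proof}
Put $u_k=w(k,k,k)$ and $Y=X/q$. By Lemma \ref{sharp}(c) and Proposition \ref{BFH},
\[
Z(\xi_0,X)=\sum_{k\geq0}u_kY^k.
\]
By the recurrence this is $N(Y)/P(Y)$ for a polynomial $N$, and its expansion at $Y=\infty$ is $-\sum_{k<0}u_kY^k$.

Write $[a,b,c]=\mathcal D(x_1^ax_2^bx_3^c)$. This vanishes unless $|a|,|b|,|c|$ are distinct and nonzero, and it equals $\pm1$ if they are $1,2,3$ in some order. Expanding \eqref{w}, we find
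\begin{multline*}
u_k=[k+3,k+2,k+1]-r[k+3,k+2,k]\\+r^2[k+3,k+1,k]-r^3[k+2,k+1,k].
\end{multline*}
Hence $u_0=1$, $u_{-1}=u_{-2}=0$ and $u_{-3}=\pm r^3$. Since $P$ is monic of degree eight and $P(0)=1$, the lemma follows.
\end{proof}

Next we let the vector vary. For $z\in\C^\times$ put
\[
b(z)=\ord_{X=z}P(X/q),\qquad \nu(z)=\min_{\xi\in\pi_v}\ \ord_{X=z}Z(\xi,X).
\]

\begin{lemma}\label{orders}
Each $P(X/q)Z(\xi,X)$ is a Laurent polynomial, so that $\nu(z)\geq-b(z)$. Moreover $\nu(z)\leq0$ for all $z$, and $\nu(z)\leq-1$ whenever $b(z)>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{sharp}(a), we may choose $\xi^\sharp$ freely in \eqref{Z}. Write $\varpi^\lambda$ for $m(\diag(\varpi^{\lambda_1},\varpi^{\lambda_2},\varpi^{\lambda_3}))$. By the Iwasawa decomposition, $\pi_v$ is spanned by the vectors $u\rho(\varpi^\lambda)\xi_0$ with $u\in N_0(F_v)$. If $\xi^\sharp$ is such a vector, then for large $k$ the $k$th term of \eqref{Z} is a constant multiple of
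\[
w(\lambda+(k,k,k))(X/q)^k.
\]
The constant is nonzero when $\lambda_1\geq\lambda_2\geq\lambda_3$, and is zero otherwise. The first assertion now follows from the recurrence.

Integrating $n_{33}(b)\xi_0$ against the Fourier transform of $\mathbf 1_{\OO^\times}$ gives a vector $\xi^\sharp$ with $\Lambda(\rho(t)\xi^\sharp)=\mathbf 1_{\OO^\times}(t)$. For this choice $Z(\xi,X)=1$, so $\nu(z)\leq0$.

Finally, let $\beta_0$ be one of the $\beta$, and suppose that no $Z(\xi,X)$ has a pole at $X=q/\beta_0$. Let $P_0$ be $P$ with all factors $Y-\beta_0$ removed. For $\lambda_1\geq\lambda_2\geq\lambda_3$, the sequence $w(\lambda+(k,k,k))$ then satisfies the recurrence with characteristic polynomial $P_0$. Thus $\mathcal D(x^{\lambda+\delta}g_0)=0$ for these $\lambda$, where
\[
g_0=P_0(x_1x_2x_3)\prod_{i=1}^3(1-rx_i^{-1}).
\]
Since $g_0$ is symmetric in the $x_i$ and $\mathcal D$ is alternating, $g_0$ belongs to the ideal
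\[
\mathfrak a=\{g:\mathcal D(gf)=0\text{ for all }f\}.
\]
This ideal is $\mathcal W$-stable, and it is proper because $\mathcal D(x^\delta)=1$. It contains $g-g(\alpha)$ for every invariant $g$. Its zero set is therefore a nonempty $\mathcal W$-stable subset of the orbit $\mathcal W\alpha$, and so is the whole orbit. In particular $g_0$ vanishes at a point of the orbit with $x_1x_2x_3=\beta_0$. But $P_0(\beta_0)\neq0$, and $x_i\neq r$ there by \eqref{JS}. This is a contradiction.
\end{proof}

The two lemmas combine to give the local result that we need.

\begin{prop}\label{pole}
There is an absolute constant $c>1$ with the following property. At every good place there is a vector $\xi_1\in\pi_v$, fixed by $H(\OO)$, such that $Z(\xi_1,X)/Z(\xi_0,X)$ has a pole at some $z$ with $q<|z|\leq q^c$.
\end{prop}

\begin{proof}
We claim that
\begin{equation}\label{claim}
\ord_{X=z}Z(\xi_0,X)>\nu(z)\quad\text{for some $z$ with }|z|>q.
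\end{equation}
Let $a(z)$ be the order of $N(X/q)$ at $z$. Lemma \ref{numerator} determines the product of the roots of $N$, and gives
\begin{equation}\label{product}
\sum_z a(z)\log_q|z/q|=\frac32.
\end{equation}
If \eqref{claim} fails, then by Lemma \ref{orders},
\[
a(z)=b(z)+\nu(z)\leq\max(b(z)-1,0)\qquad(|z|>q).
\]
Arrange that $|\alpha_i|=q^{s_i}$ with $\thf>s_1\geq s_2\geq s_3\geq0$. At the eight roots of $P(X/q)$, the quantity $\log_q|z/q|$ takes the values $\pm s_1\pm s_2\pm s_3$. Those that are positive are among
\[
s_1+s_2+s_3,\qquad s_1+s_2-s_3,\qquad s_1-s_2+s_3,\qquad|s_1-s_2-s_3|,
\]
and the bound on $a(z)$ removes one copy of the largest. So the left side of \eqref{product} is at most
\[
2s_1+|s_1-s_2-s_3|\leq3s_1<\frac32.
\]
This contradiction proves \eqref{claim}.

Fix $z$ as in \eqref{claim}. Then $a(z)>b(z)+\nu(z)\geq0$, so $z/q$ is a root of $N$. The coefficients of $N$ are fixed Laurent polynomials in $r$ and the $\alpha_i$, and its leading coefficient is $\pm q^{-3/2}$. Hence $|z|\leq q^c$ for an absolute constant $c$.

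For $g\in\widetilde H(F_v)$, let $f_\xi(g)$ be the coefficient of $(X-z)^{\nu(z)}$ in the Laurent expansion of $Z(g\xi,X)$ at $z$. By \eqref{shift} and Lemma \ref{sharp}(b), the map $\xi\mapsto f_\xi$ is a nonzero $\widetilde H(F_v)$-map into the principal series induced from $\kappa\cdot z^{-\ord t}$. Since $|z|>q$, that representation is irreducible by Proposition \ref{rankone}(a), so the map is onto. The spherical function is therefore the image of a vector $\xi_1$, which we may average over $H(\OO)$. This function is nonzero at the identity, so $Z(\xi_1,X)$ has order exactly $\nu(z)$ at $z$. Comparing with \eqref{claim} finishes the proof.
\end{proof}

\section{The Eisenstein Integral}\label{eisenstein}

In this section we prove Theorem \ref{meta}. Let $D$ be the set of square classes $d$, trivial at every place of $S$, for which $W_d\not\equiv0$. We suppose that $D$ is finite and derive a contradiction.

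We begin by choosing the cusp form. Take a pure tensor on which $W_1$ is nonzero. At each $v\in S$, average the translates of its component by $n_{33}(b)$ against $\overline\psi(b)$ over a large fractional ideal. This does not change the value of $W_1$. The new component $\xi_v'$ is killed by every Whittaker functional whose type is not close to $1$, and so by all those of nonsquare type. The same is then true of $\rho(t)\xi'_v$ for every $t$. Choose $\xi_v$ with $\xi_v^\sharp=\xi_v'$. By Proposition \ref{unfold} there is a pure tensor
\[
\phi=\Big(\bigotimes_{v\in S}\xi_v\Big)\otimes\eta\qquad\text{with}\qquad C_0(\phi)\neq0.
\]

Next we choose the Eisenstein series. For a unitary Hecke character $\mu$ and $\phi'\in\pi$, put
\[
M(\phi',s)=\int_{F^\times\backslash\A^\times}C_0(\rho(t)\phi')\,\mu(t)|t|^{s-1}\,d^\times t.
\]
This converges absolutely for $\Re s>1$, because $\Phi_{\phi'}$ is bounded and rapidly decreasing. By the injectivity of the Fourier transform, we can fix $\mu$ so that $M(\phi,2)\neq0$. Let $S'\supset S$ be a finite set of finite places such that every other finite place is good, with $\mu$ unramified and $\phi$ spherical there.

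Let $f_s$ be a standard section of the principal series of $\widetilde H(\A)$ induced from $\kappa^{-1}\mu|\cdot|^s$, chosen as follows.
\begin{itemize}
\item At finite $v\notin S'$ it is spherical.
\item At $v\in S'$ it equals $1$ on $\mathcal K_v$ and is supported on $\widetilde B_H(F_v)\mathcal K_v$. Here $\mathcal K_v$ is a small compact open subgroup of $\widetilde H(F_v)$ that fixes $\phi$.
\item At infinity its restriction $f_\infty$ to the maximal compact subgroup $\widetilde K_\infty$ is $\widetilde K_\infty$-finite, and pairs nontrivially with the nonzero continuous function $g\mapsto M(g\phi,2)$.
\end{itemize}
Let $E(g,s)$ be the Eisenstein series formed from $f_s$, and put
\[
I(\phi',s)=\int_{\widetilde K_\infty}f_\infty(g)M(g\phi',s)\,dg.
\]
Then $I(\phi,2)\neq0$. Suppose that $\phi'$ is fixed by $\mathcal K_v$ for $v\in S'$, and by $H(\OO_v)$ at all other finite places. Unfolding the Eisenstein series and using the Iwasawa decomposition, we get
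\begin{equation}\label{RS}
\int_{H(F)\backslash H(\A)}\Phi_{\phi'}(g)E(g,s)\,dg=c_0\,I(\phi',s)\qquad(\Re s>1)
\end{equation}
for a constant $c_0>0$. By Proposition \ref{rankone}(b), the function $I(\phi',s)$ continues meromorphically to $\C$ for all such $\phi'$. Its poles lie in the set of poles of $E(g,s)$, which does not depend on $\phi'$.

Now let $v\notin S'$ be a finite place at which every $d\in D$ is a square. Since $D$ is finite, there are infinitely many such places. For $\xi\in\pi_v$, let $\phi_\xi$ be the result of replacing the component $\xi_0$ of $\phi$ at $v$ by $\xi$.

\begin{prop}\label{factor}
If $\xi_1\in\pi_v$ is fixed by $H(\OO_v)$, then
\[
I(\phi_{\xi_1},s)=\frac{Z(\xi_1,X)}{Z(\xi_0,X)}\,I(\phi,s),\qquad X=\mu_v(\varpi)q_v^{-s}.
\]
\end{prop}

\begin{proof}
Choose polynomials $Q_0,Q_1$ with $Q_1\neq0$ and $Q_1(X)Z(\xi_1,X)=Q_0(X)Z(\xi_0,X)$. Let $\tau=(q_v\rho(\varpi))^{-1}$, acting on $\pi_v$. Replacing $\xi$ by $\tau\xi$ multiplies $Z(\xi,X)$ by $X$, by \eqref{shift}. For $\Re s>1$ it also multiplies $I(\phi_\xi,s)$ by $X$. It therefore suffices to show that $I(\phi_\xi,s)=0$ for
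\[
\xi=Q_1(\tau)\xi_1-Q_0(\tau)\xi_0.
\]
This vector is fixed by $\rho(\OO_v^\times)$ and has $Z(\xi,X)=0$. Hence
\begin{equation}\label{null}
\Lambda(\rho(t)\xi^\sharp)=0\qquad\text{for all }t\in F_v^\times.
\end{equation}

Let $t\in\A^\times$ and $g\in\widetilde K_\infty$. Apply \eqref{unfolded} to $\rho(t)g\phi_\xi$ with $\Sigma=S\cup\{v\}$, using Lemma \ref{sharp}(b). If $d$ is a nonsquare at some place of $S$, its term vanishes by the choice of $\phi$. Any other nonzero term has $d\in D$, so $d=t_d^2$ with $t_d\in F_v^\times$. By the uniqueness of Whittaker functionals, the dependence of $W_d$ on the vector at $v$ is then a multiple of $\Lambda\circ\rho(t_d)$, and the term vanishes by \eqref{null}. Thus $C_0(\rho(t)g\phi_\xi)=0$, and $I(\phi_\xi,s)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meta}]
With $c$ as in Proposition \ref{pole}, let
\[
\mathcal R=\{s:-c\leq\Re s\leq-1,\ 0\leq\Im s\leq1\}.
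\]
Let $\mathcal Z$ be the set of points of $\mathcal R$ that are poles of $E(g,s)$ or zeros of $I(\phi,s)$. This set is finite, since $I(\phi,s)$ is not identically zero, and it does not depend on $v$.

Take $\xi_1$ and $z$ from Proposition \ref{pole}, and let $s\in\mathcal R$ satisfy $\mu_v(\varpi)q_v^{-s}=z$. If $s\notin\mathcal Z$, then the right side in Proposition \ref{factor} has a pole at $s$, while the left side is holomorphic there. So every such $s$ lies in $\mathcal Z$.

The solutions of this equation have real part $-\log_{q_v}|z|\in[-c,-1)$, and are spaced $2\pi/\log q_v$ apart on a vertical line. Hence
\[
\#\mathcal Z\geq\frac{\log q_v}{2\pi}-1.
\]
Since $q_v$ can be taken arbitrarily large, this is a contradiction. So $D$ is infinite.
\end{proof}

\section{Central values}\label{values}

We now return to $L$-functions.

\begin{proof}[Proof of Theorem \ref{main}]
A quadratic twist of $\Pi$ is again symplectic of degree six, so we may assume that $\chi_0$ is trivial. Take $\psi$ and $\pi$ from Proposition \ref{descent}. The bound \eqref{JS} holds by the theorem of Jacquet and Shalika \cite{JS} for the $\Pi_i$. Theorem \ref{meta} gives infinitely many square classes $d$, trivial at $S$, with $W_d\not\equiv0$. For each of them $L(\thf,\Pi\otimes\chi_d)\neq0$, by Proposition \ref{descent}.
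\end{proof}

Corollary \ref{three} is a special case, since every cuspidal representation of $\PGL_2(\A)$ is symplectic.

For Corollary \ref{primitive}(a), all symmetric powers of $f$ are cuspidal by Newton and Thorne \cite{NT}. Up to finitely many Euler factors,
\[
L(s,\Sym^5f,\wedge^2)=\zeta(s)L(s,\Sym^4f)L(s,\Sym^8f).
\]
The last two factors do not vanish at $s=1$ \cite{Sha}, so $\Sym^5f$ is symplectic and Theorem \ref{main} applies.

For (b), the curve $E$ is modular \cite{DNS}. Let $\pi_E$ be its cuspidal representation, and let $\sigma$ generate $\operatorname{Gal}(K/\Q)$. By Faltings' isogeny theorem $\pi_E\not\cong\pi_E^\sigma$, so the automorphic induction $\Pi$ of $\pi_E$ to $\GL_6$ over $\Q$ is cuspidal \cite{AC}. Up to finitely many Euler factors,
\[
L(s,\Pi,\wedge^2)=\zeta_K(s)L(s,\pi_E\times\pi_E^\sigma),
\]
so $\Pi$ is symplectic, again by \cite{Sha}. Theorem \ref{main} gives the nonvanishing of $L(E^{(d)}/K,1)$. The finiteness of $E^{(d)}(K)$ then follows from Zhang's theorem \cite{Zhang} for totally real fields of odd degree.

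\appendix
\section{}

We state here the results on metaplectic groups that were used above.

The first is due to Ginzburg, Rallis and Soudry \cite[Theorem 3.1 and Chapter 11]{GRS}; see also the introduction to \cite{LM}. Their descent shows that a symplectic $\Pi$ with $L(\thf,\Pi)\neq0$ is the $\psi$-weak lift of a $\psi$-generic cuspidal representation. Conversely, if the $\psi$-weak lift of a $\psi$-generic cuspidal representation is a sum of unitary cuspidal representations, then each of them has nonzero central value. Replacing $\psi(x)$ by $\psi(dx)$ twists the weak lift by $\chi_d$. We use these facts in the following form.

\begin{prop}\label{descent}
Let $\Pi$ be symplectic of degree six, with $L(\thf,\Pi)\neq0$. For a suitable $\psi$ there is an irreducible genuine cuspidal representation $\pi$ of $\Mp_6(\A)$ with these properties.
\begin{enumerate}
\item The coefficient $W_1$ is not identically zero on $\pi$.
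\item For almost all $v$, the numbers $\alpha_{i,v}^{\pm1}$ agree up to sign with the Satake parameters of $\Pi_v$.
\item If $W_d$ is not identically zero on $\pi$, then $L(\thf,\Pi\otimes\chi_d)\neq0$.
\end{enumerate}
\end{prop}

The second combines Szpruch's uniqueness theorem \cite{Szp} with the formula of Bump, Friedberg and Hoffstein \cite{BFH91}. The sign of $r$ in \eqref{w}, and a common sign of the $\alpha_i$, depend on the normalization of the Weil index. They play no role in our argument.

\begin{prop}\label{BFH}
Let $v$ be a good place at which $\pi_v$ has a nonzero Whittaker functional $\Lambda$ of type $1$. Then $\Lambda$ is unique up to a scalar, and $\Lambda(\xi_0)\neq0$. If $\Lambda(\xi_0)=1$, then
\[
\Lambda(\rho(\varpi^\lambda)\xi_0)=
\begin{cases}
q^{-3\lambda_1-2\lambda_2-\lambda_3}\,w(\lambda)&\text{if }\lambda_1\geq\lambda_2\geq\lambda_3\geq0,\\
0&\text{otherwise,}
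\end{cases}
\]
where $w(\lambda)$ is given by \eqref{w}.
\end{prop}

The last concerns the double cover of $\SL_2$, with induction normalized. For (a) see \cite{W80}, and for (b) see \cite[Chapter IV]{MW}.

\begin{prop}\label{rankone}
\textup{(a)} At a finite place, the principal series induced from $\kappa\mu$ is irreducible unless $\mu^2=|\cdot|^{\pm1}$.

\textup{(b)} The Eisenstein series $E(g,s)$ formed from a $\widetilde K_\infty$-finite standard section converges for $\Re s>1$ and continues meromorphically to $\C$. Its poles lie in a closed discrete set independent of $g$. Away from that set it has moderate growth in $g$, locally uniformly in $s$.
\end{prop}

\end{document}
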